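\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\Poly}{\operatorname{Poly}}
\newcommand{\Span}{\operatorname{Span}_{\R}}
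\newcommand{\prop}{$(\star\star)$}

\title{\bfseries Weighted averages along Hardy functions for nilpotent groups of transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bergelson and Reilly studied weighted multiple ergodic averages of a single transformation along functions from a Hardy field. We prove that such averages converge for any transformations which generate a nilpotent group, with no independence assumption on the functions, and we identify the limit. Our condition on the weight is necessary and sufficient for the class of averages considered. As a special case, for any number of commuting transformations and any positive noninteger $c$, the averages along $[n^c]$ have the same limit as the averages along $n$, as conjectured by Frantzikinakis. We also obtain a nilpotent Szemer\'edi theorem along Hardy functions, which solves a problem of Frantzikinakis and Sclosa. The proof of convergence uses neither nilsystems nor uniformity seminorms.
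\end{abstract}

\section{Introduction}

Let $T_1,\dots,T_\ell$ be invertible measure preserving transformations of a probability space $(X,\mathscr B,\mu)$, and let $h_1,\dots,h_\ell\in L^\infty(X)$. Many extensions of Szemer\'edi's theorem come from averaging the products
\begin{equation}\label{eq:product}
T_1^{[f_1(n)]}h_1\cdots T_\ell^{[f_\ell(n)]}h_\ell
\end{equation}
over $n$, where $Th=h\circ T$ and $[y]=\lfloor y+1/2\rfloor$. One may use Ces\`aro averages or weighted averages,
\[
\E_{n\le N}x_n=\frac1N\sum_{n=1}^Nx_n,\qquad
\E^W_{n\le N}x_n=\frac1{W(N)}\sum_{n=1}^N\Delta W(n)x_n,
\]
where $W$ increases to $\infty$ and $\Delta W(n)=W(n)-W(n-1)$. A rapidly growing weight concentrates the average on a short interval ending at $N$.

Building on \cite{BMR,Ric}, Bergelson and Reilly \cite{BR} treated the weighted averages of \eqref{eq:product} when $T_1=\dots=T_\ell$ and $W,f_1,\dots,f_\ell$ lie in a Hardy field. Their proof passes to nilsystems, and this step is tied to the case of one transformation. Here we allow $T_1,\dots,T_\ell$ to generate an arbitrary nilpotent group.

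\begin{example}\label{ex:corners}
Let $c>0$ be a noninteger and suppose that $T_1,\dots,T_\ell$ generate a nilpotent group. Theorem \ref{thm:B} below gives
\[
\lim_{N\to\infty}\E_{n\le N}\,T_1^{[n^c]}h_1\cdots T_\ell^{[n^c]}h_\ell
=\lim_{N\to\infty}\E_{n\le N}\,T_1^{n}h_1\cdots T_\ell^{n}h_\ell
\]
in $L^2(X)$. On the left one may use $\lfloor n^c\rfloor=[n^c-1/2]$ instead, or the weight $W(x)=\exp(x^\beta)$ with $0<\beta<c/\lceil c\rceil$. For commuting transformations this identity was conjectured by Frantzikinakis (see \cite{Fr16,FK}), and the case $\ell=2$ was proved by Frantzikinakis and Kuca \cite{FK}.
\end{example}

A \emph{Hardy field} is a field of germs at $+\infty$ of real functions which is closed under differentiation. Every Hardy field lies in one which contains $\R(x)$ and is closed under exponentials and under logarithms of positive elements \cite{Bos}, and we work in such a field $\mathcal H$. Its elements are eventually monotone. We write $u\prec v$ if $u/v\to0$ and $u\preceq v$ if $u/v$ is eventually bounded. Nonzero $u,v$ have the \emph{same growth} if $u\preceq v\preceq u$. We will use three consequences of L'H\^opital's rule for $u,v\in\mathcal H$.
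\begin{enumerate}[label=(H\arabic*)]
\item If $v\ne0$ tends to $0$ or $\pm\infty$, then $u\prec v$ implies $u'\prec v'$, and $u\preceq v$ implies $u'\preceq v'$.
\item If $x^{-C}\preceq u\preceq x^C$ for some $C$, then $u'/u\preceq1/x$. Hence $u(x+y)/u(x)\to1$ when $y=o(x)$.
\item If $|u|\to\infty$, then $u'\succ x^{-1-\delta}$ for every $\delta>0$.
\end{enumerate}
Throughout, $W\in\mathcal H$ tends to $\infty$ and satisfies $\log W\prec x$, and $f=(f_1,\dots,f_\ell)$ is a tuple of elements of $\mathcal H$ with $f_i\preceq x^C$ for some $C$. Finitely many values of $n$ do not affect any of our limits, so we regard $\Delta W(n)/W(N)$ as a probability distribution on $\{1,\dots,N\}$.

\begin{definition}
The pair $(f,W)$ has \emph{property} \prop{} if
\[
|g^{(d)}|^{1/d}\succ(\log W)'
\]
whenever $g\in\Span\{f_1,\dots,f_\ell\}+\R[x]$ and $d\in\N$ satisfy $x^{d-1}\prec g\prec x^d$.
\end{definition}

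\begin{remark}\label{rem:star}
If $W\preceq x$, the condition is automatic for $d\ge2$ by (H3), and for $d=1$ it says that $g\succ\log W$. So in this range \prop{} is property (WP) of \cite{BMR}. Property $(\star)$ of \cite{BR} amounts to the same condition with $\Q[x]$ in place of $\R[x]$. Some strengthening of $(\star)$ is needed: Example \ref{ex:counter} satisfies $(\star)$ as it is stated there, and its averages diverge for a single transformation. We do not treat families which satisfy $(\star)$ but not \prop.
\end{remark}

Let $\Poly(f)$ be the set of $q\in\R[x]$ such that $\xi\cdot f-q\to0$ for some $\xi\in\R^\ell$. It is \emph{jointly intersective} if it lies in the real span of finitely many integer polynomials which have a common root modulo every natural number. For $T_1=\dots=T_\ell$, the three conclusions of \cite[Theorem A]{BR} are convergence of the weighted averages of \eqref{eq:product}, a product formula for the limit when the $f_i$ are suitably independent, and multiple recurrence when $\Poly(f)$ is jointly intersective.

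Less has been known for several transformations. When they commute, Ces\`aro convergence was proved for nonpolynomial functions of different growth in \cite{Fr15}, under independence assumptions in \cite{DKKST}, and for two equal functions in \cite{FK}. For nilpotent groups, Walsh \cite{Wal} proved convergence along integer polynomials, and Liu \cite{Liu} has extended this to generalized polynomials. Limit formulas for $2$-step groups and polynomials of distinct degrees are given in \cite{KKS}.

To state our main result, let $G$ be a nilpotent group of measure preserving transformations of $X$, which we multiply as operators on $L^\infty(X)$. A map $P:\Z^k\to G$ is \emph{polynomial} if it is a finite product of maps $m\mapsto T^{q(m)}$, where $T\in G$ and $q$ is an integer valued polynomial. A \emph{polynomial product} on $\Z^k$ is a function
\[
\Psi(m)=\prod_{i=1}^r P_i(m)h_i,
\]
where the $P_i$ are polynomial maps into such a group and $h_i\in L^\infty(X)$. Rounding coordinatewise, we can write \eqref{eq:product} as $\Psi([f(n)])$.

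Let $V\subseteq\R^\ell$ be the orthogonal complement of
\[
\{\xi\in\R^\ell:\ \xi\cdot f-q\to0\text{ for some }q\in\R[x]\},
\]
and let $f^\perp$ be the orthogonal projection of $f$ onto $V^\perp$. Then
\begin{equation}\label{eq:p}
f^\perp=p+o(1),
\end{equation}
where $p$ is a $V^\perp$-valued polynomial with coordinates in $\Poly(f)$. The next theorem says that the remaining part of $f(n)$ can be replaced by a free variable in $V$.

\begin{maintheorem}\label{thm:A}
The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item The pair $(f,W)$ has property \prop.
\item For every polynomial product $\Psi$ on $\Z^{1+\ell}$, the averages $\E^W_{n\le N}\Psi(n,[f(n)])$ converge in $L^2(X)$.
\end{enumerate}
When they hold, for every F\o lner sequence $(\Phi_N)$ in $V$ we have
\begin{equation}\label{eq:formula}
\lim_{N\to\infty}\E^W_{n\le N}\Psi(n,[f(n)])
=\lim_{N\to\infty}\E_{n\le N}\,\E_{v\in\Phi_N}\Psi(n,[f^\perp(n)+v]),
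\end{equation}
where $\E_{v\in\Phi_N}$ is the average with respect to Haar measure on $V$. In particular, the limit does not depend on $W$.
\end{maintheorem}

The formula yields counterparts of the other two conclusions of \cite[Theorem A]{BR}.

\begin{maintheorem}\label{thm:B}
Assume \prop, and let $h_i^*$ be the projection of $h_i$ onto the $T_i$-invariant functions.
\begin{enumerate}[label=(\roman*)]
\item If $V=\R^\ell$, the limit \eqref{eq:formula} equals $\lim_{N\to\infty}\E_{n,m_1,\dots,m_\ell\le N}\Psi(n,m)$. In particular, the weighted averages of \eqref{eq:product} converge to $h_1^*\cdots h_\ell^*$ whenever $T_1,\dots,T_\ell$ generate a nilpotent group.
\item If $T_1,\dots,T_\ell$ commute, the last conclusion holds under the weaker assumption that $|\xi\cdot f-q|\to\infty$ for all nonzero $\xi\in\R^\ell$ and all $q\in\Q[x]$.
\end{enumerate}
\end{maintheorem}

Say that $q_1,\dots,q_s\in\Z[x]$ are \emph{good for recurrence} if
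\[
\liminf_{N\to\infty}\E_{n\le N}\,\nu\Big(B\cap\bigcap_i\big(S_{i,1}^{q_1(n)}\cdots S_{i,s}^{q_s(n)}\big)^{-1}B\Big)>0
\]
for every finite family of commuting invertible transformations $S_{i,j}$ preserving a probability measure $\nu$, and every $B$ with $\nu(B)>0$.

\begin{maintheorem}\label{thm:C}
Assume \prop. Let $P_1,\dots,P_r:\Z^\ell\to G$ be polynomial maps with $P_i(0)=1$, and let $\mu(A)>0$. Then
\begin{equation}\label{eq:rec}
\lim_{N\to\infty}\E^W_{n\le N}\,\mu\Big(A\cap\bigcap_{i=1}^rP_i([f(n)])^{-1}A\Big)>0
\end{equation}
in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item The polynomials in $\Poly(f)$ have a common integer zero.
\item $P_i(m)=T^{m_i}$ for a single transformation $T$, and $\Poly(f)$ is jointly intersective.
\item $P_i(m)=T_i^{m_i}$ for commuting $T_i$, and $\Poly(f)$ lies in the real span of polynomials which are good for recurrence.
\end{enumerate}
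\end{maintheorem}

We do not prove \eqref{eq:rec} for several transformations under joint intersectivity alone. That statement contains the conjecture of Bergelson, Leibman and Lesigne \cite{BLL}, which is open even for three equal polynomials (see \cite{FS}). Part (iii) shows that, for commuting transformations, the only missing ingredient is the purely polynomial assertion that jointly intersective polynomials are good for recurrence.

\subsection{Outline of the paper}

Section \ref{sec:cor} derives Theorems \ref{thm:B} and \ref{thm:C} from Theorem \ref{thm:A} and gives applications. Section \ref{sec:nec} shows that \prop{} is necessary. In Section \ref{sec:prelim} we introduce a class of correlation functions on $\R^b\times\Z^a$. In Section \ref{sec:generic} we state a criterion for a sequence to give every correlation its mean value, and we deduce Theorem \ref{thm:A} from it. Section \ref{sec:criterion} proves the criterion. The main new point is that rounding makes correlations essentially continuous in the real variables. Because of this, invariance under the shift $n\mapsto n+k$, which acts unipotently on the differences of a Hardy function, forces invariance under real translations.

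\section{Corollaries and applications of Theorem \ref{thm:A}}\label{sec:cor}

In this section, densities in $\N\times V$ are taken along the sets $\{1,\dots,N\}\times\{|v|\le N\}$, and $\|y\|$ is the distance from $y$ to $\Z^\ell$ in the maximum norm.

\begin{proof}[Proof of Theorem \ref{thm:B}]
In (i) we have $f^\perp=0$. Take $\Phi_N=[\frac12,N+\frac12)^\ell$ in \eqref{eq:formula}. For the products \eqref{eq:product}, the resulting average factors and the mean ergodic theorem applies.

In (ii), each coordinate of $p(n)+v$ either depends on $v$ or is a polynomial in $n$ with an irrational nonconstant coefficient. It is therefore uniformly distributed modulo $1$, and $[f^\perp(n)+v]=[p(n)+v]$ outside a set of density zero. Let $v_1,\dots,v_b$ be a basis of $V$ and put $\tilde f=p+\sum_jx^{j/(b+1)}v_j$. By \eqref{eq:formula}, the weighted averages along $f$ and the Ces\`aro averages along $\tilde f$ have the same limit. Moreover, $\xi\cdot\tilde f-q\succ\log x$ for all $\xi\ne0$ and $q\in\Q[x]$. Under this condition, \cite[Theorem 1.4]{DKKST} states that the Ces\`aro limit for commuting transformations is $h_1^*\cdots h_\ell^*$.
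\end{proof}

For Theorem \ref{thm:C} we need Leibman's nilpotent Szemer\'edi theorem.

\begin{theorem}[\cite{Lei}]\label{thm:leibman}
If $Q_1,\dots,Q_r$ are polynomial maps from $\Z$ to a nilpotent group of measure preserving transformations, $Q_i(0)=1$ and $\mu(B)>0$, then $\mu(\bigcap_iQ_i(k)^{-1}B)>0$ for some $k\in\N$.
\end{theorem}

Put $P_0=1$ and $C(m)=\int\prod_{i=0}^rP_i(m)1_A\,d\mu$. A standard compactness argument makes Theorem \ref{thm:leibman} uniform.

\begin{lemma}\label{lem:uniform}
For all $\delta>0$ and $D\in\N$ there is $K\in\N$ with the following property. If $m_0,\dots,m_D\in\Z^\ell$ and $C(m_0)\ge\delta$, then $C(m_0+km_1+\dots+k^Dm_D)\ge1/K$ for some $1\le k\le K$.
\end{lemma}

\begin{proof}
Suppose that for every $K$ the polynomial $m^K(k)=\sum_jk^jm^K_j$ is a counterexample. Define $B_K$ and $Q_{i,K}$ by
\[
1_{B_K}=\prod_iP_i(m_0^K)1_A,\qquad Q_{i,K}(k)=P_i(m^K(k))P_i(m_0^K)^{-1}.
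\]
Then $\mu(B_K)\ge\delta$, and $\int\prod_iQ_{i,K}(k)1_{B_K}\,d\mu\le C(m^K(k))<1/K$ for $1\le k\le K$. The nilpotent group $G^{\N}$ acts on an ultrapower of $(X,\mu)$. Expanding the exponents in the basis $\binom kj$ shows that $k\mapsto(Q_{i,K}(k))_K$ is a polynomial map into $G^\N$. The ultraproduct of the sets $B_K$ now contradicts Theorem \ref{thm:leibman}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By \eqref{eq:p} and \eqref{eq:formula}, the limit is positive as soon as one of the sets
\[
\Omega_K=\{(n,v)\in\N\times V:\ \|p(n)+v\|\le1/4,\ C([p(n)+v])\ge1/K\}
\]
has positive upper density.

(i) Let $n_0$ be the common zero and write $p(n_0+n)=\sum_{j=1}^D\alpha_jn^j$. Take $K$ from Lemma \ref{lem:uniform} with $\delta=\mu(A)=C(0)$, and put $\varepsilon=1/(4(D+1)K^D)$. By Weyl's theorem, the pairs $(n,v)$ with $\|v\|\le\varepsilon$ and $\|\alpha_jn^j\|\le\varepsilon$ for all $j$ form a set of positive lower density. For such a pair and $k\le K$, the point $p(n_0+kn)+kv$ is within $1/4$ of $k[v]+\sum_jk^j[\alpha_jn^j]$. So, if $n>|n_0|$, then $(n_0+kn,kv)\in\Omega_K$ for some $k\le K$. Some value of $k$ serves a set of pairs of positive upper density, and hence $\Omega_K$ has positive upper density.

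(ii) Under this hypothesis, \cite[Theorem B]{BMR} gives \eqref{eq:rec} for a suitable weight $\widetilde W\preceq x$, which satisfies (WP). By Remark \ref{rem:star} and Theorem \ref{thm:A}, the limits for $W$ and $\widetilde W$ agree.

(iii) Write $p_i=\sum_j\alpha_{i,j}q_j$, where the $q_j$ are good for recurrence. Define commuting flows on $X\times[0,1)^\ell$ by letting $S_i^t$ send $(x,u)$ to the point obtained by applying $T_i^{\lfloor u_i+t\rfloor}$ to $x$ and adding $t$ to $u_i$ modulo $1$. Let $B=A\times[0,1/8)^\ell$. The measure of $B\cap\bigcap_iS_i^{-y_i}B$ is at most $C([y])$, and it is zero unless $\|y\|\le1/8$. Taking $S_{i,j}=S_i^{\alpha_{i,j}}$, we find $\delta>0$ and a set of $n$ of positive lower density on which $\|p(n)\|\le1/8$ and $C([p(n)])\ge\delta$. Take $K$ from Lemma \ref{lem:uniform} with $D=1$. For these $n$ and for $\|v\|\le1/(8K)$, we have $(n,kv)\in\Omega_K$ for some $k\le K$. We conclude as in (i).
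\end{proof}

\begin{corollary}\label{cor:frac}
Let each $f_i$ be a finite real linear combination of powers $x^\alpha$ with $\alpha>0$, and let $T_1,\dots,T_\ell$ generate a nilpotent group. Then the Ces\`aro averages of \eqref{eq:product} converge in $L^2(X)$, and for $\mu(A)>0$,
\[
\lim_{N\to\infty}\E_{n\le N}\,\mu\big(A\cap T_1^{-[f_1(n)]}A\cap\dots\cap T_\ell^{-[f_\ell(n)]}A\big)>0.
\]
\end{corollary}

\begin{proof}
Property \prop{} holds with $W(x)=x$, and every element of $\Poly(f)$ vanishes at $0$.
\end{proof}

For commuting transformations and pairwise nonproportional $f_i$, this recurrence statement is \cite[Problem 2]{FS}. Next we extend \cite[Theorem 1.4]{BR}, which is the case $P_i(m)=T^{im}$ of the following.

\begin{corollary}
Let $g\in\mathcal H$ satisfy $x^{d-1}\prec g\prec x^d$ for some $d\in\N$. Let $P_1,\dots,P_r:\Z\to G$ be polynomial maps with $P_i(0)=1$, and let $\mu(A)>0$. Then the set of $n$ with $\mu(A\cap\bigcap_iP_i([g(n)])^{-1}A)>0$ contains arbitrarily long intervals.
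\end{corollary}

\begin{proof}
Fix $\ell$ and put $f_j=\sum_{i<d}j^ig^{(i)}/i!$ for $1\le j\le\ell$, so that $g(n+j)=f_j(n)+o(1)$. We have $\Poly(f)=\{0\}$, and \prop{} holds with $W=|g^{(d-1)}|$. Each $f_j$ is uniformly distributed modulo $1$ with respect to $\E^W$, for instance by Theorem \ref{thm:hardy} below. Hence $[g(n+j)]=[f_j(n)]$ outside a set of weighted density zero. Apply Theorem \ref{thm:C}(i) to the maps $m\mapsto P_i(m_j)$ for all $i,j$.
\end{proof}

\begin{example}
Let $E\subseteq\Z^k$ have positive upper density, let $F\subseteq\Z^k$ be finite, and let $0<\varepsilon<1/2$. The weight $W(x)=\exp(x^{3/4-\varepsilon/2})$ gives mass $1-o(1)$ to $[N-N^{1/4+\varepsilon},N]$. By Theorem \ref{thm:C} and Furstenberg's correspondence principle, for every large $N$ this interval contains an $n$ such that $E$ contains a translate of $[n^{3/2}]\cdot F$.
\end{example}

\section{Necessity of the condition on the weight}\label{sec:nec}

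From now on we write $e(y)=e^{2\pi iy}$ and $\Lambda=1/(\log W)'$. By (H1) and (H3), $1\prec\Lambda\prec x^2$.

\begin{lemma}\label{lem:diverge}
Let $g\in\mathcal H$ satisfy $x^{d-1}\prec g\prec x^d$ and $g^{(d)}\preceq\Lambda^{-d}$. Put $S_N(\lambda)=\E^W_{n\le N}e(\lambda g(n))$. There are arbitrarily small $\lambda>0$ for which each of the inequalities $\operatorname{Re}S_N(\lambda)>1/2$ and $\operatorname{Re}S_N(\lambda)<-1/2$ holds for infinitely many $N$.
\end{lemma}

\begin{proof}
First let $d=1$. The $n\le N$ with $W(n)\ge W(N)/10$ have mass at least $9/10-o(1)$, and for them $g(n)=g(N)+O(1)$. Thus $|S_N(\lambda)-e(\lambda g(N))|\le1/5+O(\lambda)+o(1)$. Since $|g|\to\infty$ and $g'\to0$, every small $\lambda>0$ works.

Now let $d\ge2$. By (H3), $\Lambda^d\preceq1/g^{(d)}\prec x^{d/(d-1)}$, so $\Lambda^{d-1}\prec x$. By (H2), the interval $[N-3\Lambda(N),N]$ has mass $1-e^{-3}+o(1)>9/10$, and on it
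\[
g(n)=\sum_{i<d}a_i(n-N)^i+O(1),\qquad a_i=g^{(i)}(N)/i!.
\]
We have $|a_{d-1}|\to\infty$, and $a_{i-1}/a_i\succeq N\succ\Lambda(N)^i$ for $1\le i<d$.

Fix a small $\varepsilon>0$ and an open interval $I\subseteq(0,\varepsilon)$. For large $N$, choose successively intervals $I\supseteq I_{d-1}\supseteq\dots\supseteq I_1$ such that $I_i$ has length $\varepsilon\Lambda(N)^{-i}/|a_i|$ and $\lambda a_i$ is within $\varepsilon\Lambda(N)^{-i}$ of an integer for $\lambda\in I_i$. This is possible because $|a_{d-1}||I|\to\infty$ and $|a_{i-1}||I_i|\to\infty$. For either sign there is then $\lambda\in I_1$ with $e(\lambda a_0)=\pm1$, and it satisfies $|S_N(\lambda)\mp1|\le1/5+O(\varepsilon)$. Hence, for either sign and every $N_0$, the open set
\[
\{\lambda\in(0,\varepsilon):\ \pm\operatorname{Re}S_N(\lambda)>1/2\text{ for some }N\ge N_0\}
\]
is dense in $(0,\varepsilon)$. The Baire category theorem finishes the proof.
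\end{proof}

\begin{proof}[Proof of the implication (ii)$\Rightarrow$(i) in Theorem \ref{thm:A}]
If \prop{} fails, Lemma \ref{lem:diverge} applies to some $g=\xi\cdot f+q$ with $q\in\R[x]$. Since
\[
e(\lambda q(n)+\lambda\xi\cdot[f(n)])=e(\lambda g(n))+O(\lambda),
\]
the weighted averages of the left side diverge for some $\lambda$. Let $P(n,m)$ be the rotation of $\R/\Z$ by $\lambda q(n)+\lambda\xi\cdot m$, and let $h(y)=e(y)$. Then (ii) fails for $\Psi=Ph$.
\end{proof}

\begin{example}\label{ex:counter}
Let $W(x)=x$ and $f=(x,\,2x,\,3x,\,\sqrt2x^3+x^2+\log\log x)$. A linear combination which involves $f_4$ has an irrational coefficient at $x^3$ or at $x^2$, so property $(\star)$ of \cite{BR} holds. The proof above, with $g=\log\log x$, gives $\lambda$ such that the Ces\`aro averages of $e(\lambda[f_4(n)]-\lambda\sqrt2n^3-\lambda n^2)$ diverge.

Given $\alpha_1,\alpha_2,\alpha_3\in\R$, there are a unipotent affine map $T$ of a torus and characters $u_1,u_2,u_3$ with $u_j(T^ny)=e(\alpha_jn^j+\text{terms of lower degree in }n)$. Taking $j$th differences gives $\prod_{i=0}^jT^{in}u_j^{(-1)^{j-i}\binom ji}=e(j!\alpha_jn^j)$. So for suitable characters $h_0,\dots,h_4$,
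\[
\prod_{i=1}^4T^{[f_i(n)]}h_i=h_0\cdot e(\alpha_1[f_4(n)]+6\alpha_3n^3+2\alpha_2n^2).
\]
For appropriate $\alpha_j$, the Ces\`aro averages of this product diverge.
\end{example}

\section{Preliminaries}\label{sec:prelim}

\subsection{Nilpotent groups and means}

Fix $X$ and $G$ for the rest of the paper. We may assume that $G$ is finitely generated. After passing to a free nilpotent group which maps onto it, we may also assume that $G$ is torsion free; the action need not be faithful. Then $G$ has Mal'cev coordinates $x_1,\dots,x_M:G\to\Z$, in which products and powers are given by polynomials \cite[\S17]{KM}. We number them so that $G_j=\{x_{j+1}=\dots=x_M=0\}$ is a subgroup on which $x_j$ is a homomorphism. A map $\Z^k\to G$ is polynomial exactly when its coordinates are polynomials.

A \emph{mean} on a set $S$ is a positive linear functional $\m$ on the bounded functions on $S$ with $\m(1)=1$. We write $\m_s$ to display the variable. Means act weakly on bounded Hilbert space valued functions, and $\|\m_sF(s)\|^2\le\m_s\|F(s)\|^2$. A probability measure extends to a mean by the Hahn--Banach theorem. Iterated means, and limits of means along an ultrafilter, are means.

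The letter $Z$ always denotes a group $\R^b\times\Z^a$ with $a,b\ge0$, whose elements we write as $z=(t,n)$. An \emph{affine map} between such groups is a map
\begin{equation}\label{eq:affine}
\sigma(t,n)=(Ut+t_0,\,Bn+n_0),
\end{equation}
where $U$ is a real matrix and $B$ is an integer matrix. It is \emph{unipotent} if $U$ and $B$ are. A mean $\rho$ on $Z$ is \emph{$\sigma$-invariant} if $\rho(c\circ\sigma)=\rho(c)$ for all bounded uniformly continuous $c$. It is \emph{invariant} if this holds for all translations. Limits of F\o lner averages are invariant means.

\subsection{Correlations}

The next definition replaces rounding by a continuous cutoff. It also includes an auxiliary parameter, so that the resulting class is closed under taking means.

\begin{definition}
A \emph{basic family} on $Z$, indexed by a set $S$, is a family of maps $F_s:Z\to L^\infty(X)$ of the form
\begin{equation}\label{eq:basic}
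F_s(z)=\sum_{m\in\Z^k}\phi_s(\pi_s(z)-m)\prod_{i=1}^rP_{i,s}(m)h_{i,s}.
\end{equation}
Here $\phi_s:\R^k\to\C$ is Lipschitz and compactly supported, $\pi_s(t,n)=\Xi_st+p_s(n)$ with $\Xi_s$ linear and $p_s:\Z^a\to\R^k$ polynomial, and $P_{i,s}:\Z^k\to G$ is polynomial. The numbers $k,r\in\N$ are fixed. We require bounds independent of $s$ for the supports and Lipschitz constants of the $\phi_s$, for $\|\Xi_s\|$ and $\|h_{i,s}\|_\infty$, and for the degrees of $p_s$ and of the coordinates of $P_{i,s}$. The coefficients of these polynomials are unrestricted.

A \emph{correlation} on $Z$ is a function $c(z)=\m_s\int F_s(z)\,d\mu$, where $(F_s)$ is a basic family and $\m$ is a mean on $S$.
\end{definition}

Given $(S,\m)$, let $\mathcal K$ be the Hilbert space obtained from the bounded families $u=(u_s)$ in $L^\infty(X)$ with the form $\langle u,u'\rangle=\m_s\int u_s\overline{u_s'}\,d\mu$. We regard a basic family, together with a mean on its index set, as a map $F:Z\to\mathcal K$.

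\begin{lemma}\label{lem:closure}
Basic families and correlations are bounded and uniformly continuous. If $F$ is a basic family and $c$ is a correlation on $Z$, then the following are correlations:
\begin{enumerate}[label=(\roman*)]
\item $c\circ\sigma$, for any affine map $\sigma$ into $Z$;
\item $z\mapsto\m'_yc(z+y)$, for any mean $\m'$ on $Z$;
\item $z\mapsto\langle F(z),u\rangle$ for any bounded family $u$, and $(z,z')\mapsto\langle F(z),F(z')\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sum \eqref{eq:basic} has boundedly many nonzero terms at each point, and these are uniformly Lipschitz in $t$. For (i), replace $\pi_s$ by $\pi_s\circ\sigma$. For (ii), use the index set $Z\times S$ with the iterated mean. For (iii), note that conjugates and products of basic families are basic, as one sees by concatenating the summation variables.
\end{proof}

\section{Reduction to a criterion for genericity}\label{sec:generic}

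In this section we deduce Theorem \ref{thm:A} from Theorems \ref{thm:mean} and \ref{thm:criterion}, which are proved in Section \ref{sec:criterion}. The first is a variant of the theorems of Walsh \cite{Wal} and Liu \cite{Liu}.

\begin{theorem}\label{thm:mean}
If $c$ is a correlation on $Z$, then all invariant means on $Z$ assign the same value $\M(c)$ to $c$.
\end{theorem}

A surjective affine map $\sigma$ sends invariant means to invariant means, so $\M(c\circ\sigma)=\M(c)$. On a product of groups, $\M$ may be computed as an iterated mean.

\begin{definition}
Let $(z_N)$ be a sequence of $Z$-valued random variables, and let $\Ex$ denote expectation. The sequence is \emph{generic} if $\Ex c(z_N)\to\M(c)$ for every correlation $c$. It is \emph{almost $\sigma$-invariant} if $\Ex c(\sigma z_N)-\Ex c(z_N)\to0$ for every bounded uniformly continuous $c$.
\end{definition}

Genericity is preserved by surjective affine maps. It is unaffected by changing the law by $o(1)$ in total variation, or the real coordinates by $o(1)$ in probability. A sequence in the trivial group is generic.

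\begin{theorem}\label{thm:criterion}
Suppose that one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $H$ is the subgroup of $Z$ spanned by some of the coordinates, and $(z_N)$ is almost invariant under each translation by an element of $H$.
\item $(z_N)$ is almost invariant under a unipotent map \eqref{eq:affine}, and $H=(U-I)\R^b\times\{0\}$.
\end{enumerate}
If the image of $(z_N)$ in $Z/H$ is generic, then $(z_N)$ is generic.
\end{theorem}

\subsection{Hardy functions are generic}

\begin{theorem}\label{thm:hardy}
Let $g_1\prec\dots\prec g_b$ belong to $\mathcal H$. Suppose that $x^{d_j-1}\prec g_j\prec x^{d_j}$ with $d_j\in\N$, and that $|g_j^{(d_j)}|^{-1/d_j}\prec\Lambda$. Let $n=n_N$ have the law $\Delta W(n)/W(N)$ on $\{1,\dots,N\}$, and let $\omega=\omega_N$ be a generic sequence independent of $n$. Then $(g_1(n),\dots,g_b(n),n,\omega)$ is generic.
\end{theorem}

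Taylor expansion on short intervals is used here as in \cite{Fr10,Tsi,DKKST}, and changes of variable for sublinear functions as in \cite{BMR,Ric}.

\begin{proof}
We start with a way to apply Theorem \ref{thm:criterion}(i). Suppose that, conditionally on some random data, a real coordinate $u$ of $z_N$ has a density which is monotone on an interval, zero outside it, and at most $\varepsilon$. Suppose also that the other real coordinates are $\varepsilon$-Lipschitz functions of $u$, that the integer coordinates are fixed, and that $\varepsilon\to0$ in probability. Translating the density by $v$ changes it by at most $2\varepsilon|v|$ in $L^1$. So $(z_N)$ is almost invariant under translations of $u$, and in proving genericity we may \emph{delete} $u$.

\medskip\noindent\textbf{Step 1: Short intervals.}
Call $g_j$ \emph{fast} if $g_j\succ x^\delta$ for some $\delta>0$, and \emph{slow} otherwise. By (H1) and (H3), there is $\delta\in(0,1)$ such that $|g_j^{(d_j)}|^{-1/d_j}\prec x^{1-\delta}$ for all fast $g_j$. Choose a positive $L\in\mathcal H$ with
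\[
1\prec L\prec\min(\Lambda,x^{1-\delta}),\qquad g_j^{(d_j)}L^{d_j}\succ1\quad\text{for all fast }g_j.
\]
Since $g_j^{(i)}\preceq x^{d_j+1/2-i}$, we have $g_j^{(i)}x^{i(1-\delta)}\to0$ for all large $i$. Between positive functions $u\prec v$ there are infinitely many growth rates $u^\theta v^{1-\theta}$. We may therefore choose $L$ so that no $g_j^{(i)}L^i$ with $i\ge1$ has a finite nonzero limit.

For fast $g_j$, let $D_j\ge d_j$ be the largest $i$ with $g_j^{(i)}L^i\succ1$. Put $\varepsilon_j=g_j^{(D_j)}$, which tends to $0$. If $Q_{j,x}$ is the Taylor polynomial of $g_j$ at $x$ of degree $D_j$, then $g_j=Q_{j,x}+o(1)$ uniformly on $[x,x+L(x)]$. A slow $g_j$ satisfies $g_j'L\to0$, so it equals $g_j(x)+o(1)$ there.

Starting from a large $x_1\in\N$, divide the integers into consecutive blocks $[x,x+\lfloor L(x)\rfloor)$. We have $W'=W/\Lambda$ and $L\prec\min(\Lambda,x)$. So by (H2), $\Delta W$ is constant on a block up to a factor $1+o(1)$, and the block containing $N$ has mass $o(1)$. Up to $o(1)$ in total variation, we can thus generate $n$ by choosing a random block, with left endpoint $x$, and then choosing $n$ uniformly in it. Note that $x\to\infty$ in probability.

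Let $y$ consist of $\omega$ and the values $g_j(x)$ of the slow functions. From now on $j$ ranges over the fast indices. We must show that $((Q_{j,x}(n))_j,y,n)$ is generic.

\medskip\noindent\textbf{Step 2: The slow functions.}
We show that $y$ is generic. At a cost of $o(1)$, replace $x$ by a real random variable with density proportional to $W'$ on $[x_1,N]$. Let $g$ be the slow function of largest growth. The density of $g(x)$, expressed in terms of $x$, is
\[
\frac{W(x)}{W(N)-W(x_1)}\cdot\frac{(\log W)'(x)}{|g'(x)|}.
\]
This is monotone in $x$ if $x_1$ is large, and it tends to $0$ uniformly as $N\to\infty$. Every other slow function $\tilde g$ satisfies $\tilde g'\prec g'$. Conditioning on $\omega$, and discarding a range of small $x$ of probability $o(1)$, we may delete $g(x)$. Repeating this leaves only $\omega$, which is generic.

\medskip\noindent\textbf{Step 3: A random step size.}
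Choose a basis $(\eta_\alpha)$ of $\Span\{\varepsilon_j\}$ consisting of positive functions of pairwise different growth. They all tend to $0$. Let $D\ge1$ be an upper bound for the $D_j$. Choose a positive $K\in\mathcal H$ with $1\prec K\prec L$ and $\varepsilon_jK^{D_j}\succ1$ for all $j$. By avoiding finitely many growth rates for $K$, we arrange that $1$ and the functions $\eta_\alpha K^i$, $1\le i\le D$, have pairwise different growth. Let
\[
J=\{(\alpha,i):\ 1\le i\le D,\ \eta_\alpha K^i\succ1\}.
\]
For each $\alpha$ which occurs in $J$, let $i_\alpha$ be the least $i$ with $(\alpha,i)\in J$. Then
\begin{equation}\label{eq:small}
\eta_\alpha K^i\to0\qquad\text{for }0\le i<i_\alpha.
\end{equation}
Below, $K,L,\eta_\alpha,\varepsilon_j$ are evaluated at the endpoint $x$. Given $x$, let $k$ be a uniformly distributed integer in $[K,2K]$, independent of $n$ and $\omega$. We claim that
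\begin{equation}\label{eq:z1}
\big((\eta_\alpha k^{i_\alpha})_\alpha,\,y,\,n,\,k\big)
\end{equation}
is generic. By \eqref{eq:small}, it is almost invariant under translations of its last two coordinates, so Theorem \ref{thm:criterion}(i) allows us to drop them. Again by \eqref{eq:small}, we may then replace $k$ by $K\kappa$ with $\kappa$ uniform in $[1,2]$. The first coordinates become $A_\alpha\kappa^{i_\alpha}$, where the $A_\alpha=\eta_\alpha K^{i_\alpha}$ tend to $\infty$ and have different growth. Condition on $x$ and $\omega$. The coordinate with the largest $A_\alpha$ has a monotone density bounded by $1/A_\alpha$, and the others have derivative $o(1)$ with respect to it. We can therefore delete these coordinates one at a time, and the claim follows from Step 2.

\medskip\noindent\textbf{Step 4: The shift $k\mapsto k+1$.}
Consider
\begin{equation}\label{eq:z2}
\big((\eta_\alpha k^i)_{(\alpha,i)\in J},\,y,\,n,\,k\big).
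\end{equation}
By \eqref{eq:small} and the binomial theorem, this sequence is almost invariant under the unipotent map which fixes $y$ and $n$ and acts by
\[
t_{\alpha,i}\mapsto\sum_{i'=i_\alpha}^i\binom{i}{i'}t_{\alpha,i'},\qquad k\mapsto k+1.
\]
For this map, $H$ is spanned by the coordinates $t_{\alpha,i}$ with $i>i_\alpha$, so the image of \eqref{eq:z2} modulo $H$ is \eqref{eq:z1}. By Theorem \ref{thm:criterion}(ii), \eqref{eq:z2} is generic.

Write $\varepsilon_j=\sum_\alpha\lambda_{j,\alpha}\eta_\alpha$. Up to $o(1)$, the number $\varepsilon_jk^{D_j}$ is the value on \eqref{eq:z2} of the linear form $\sum_{\alpha:(\alpha,D_j)\in J}\lambda_{j,\alpha}t_{\alpha,D_j}$. Let $\eta_{\alpha(j)}$ be the basis element of largest growth which occurs in $\varepsilon_j$. The pairs $(\alpha(j),D_j)$ lie in $J$. They are distinct, because $g_j\prec g_{j'}$ implies $g_j^{(i)}\prec g_{j'}^{(i)}$ for all $i$ by (H1). So the linear forms are independent, by triangularity. It follows that
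\begin{equation}\label{eq:z3}
\big((\varepsilon_jk^{D_j})_j,\,y,\,n,\,k\big)
\end{equation}
is generic.

\medskip\noindent\textbf{Step 5: The shift $n\mapsto n+k$.}
Write $\partial_kQ(n)=Q(n+k)-Q(n)$ and consider
\begin{equation}\label{eq:z4}
\big((\partial_k^iQ_{j,x}(n))_{j,\ 0\le i\le D_j},\,y,\,n,\,k\big).
\end{equation}
Since $K\prec L$, replacing $n$ by $n+k$ changes the law of $(x,n,k)$ by $o(1)$. So \eqref{eq:z4} is almost invariant under the unipotent map given by
\[
t_{j,i}\mapsto t_{j,i}+t_{j,i+1}\quad(i<D_j),\qquad n\mapsto n+k,
\]
with the other coordinates fixed. Now $H$ is spanned by the $t_{j,i}$ with $i<D_j$. As $\partial_k^{D_j}Q_{j,x}=\varepsilon_jk^{D_j}$, the image modulo $H$ is \eqref{eq:z3}. Hence \eqref{eq:z4} is generic, and so is its projection $((Q_{j,x}(n))_j,y,n)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

\begin{proof}[Proof of the implication (i)$\Rightarrow$(ii) and of \eqref{eq:formula}]
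Choose $C\in\N$ with $f_i\preceq x^C$ for all $i$. Pick one function of each growth rate occurring in $\Span\{f_1,\dots,f_\ell,1,x,\dots,x^C\}$, including the monomials among the choices. These functions form a basis. Let $g_1\prec\dots\prec g_b$ be those which are not monomials and do not tend to $0$. By \prop, they satisfy the hypotheses of Theorem \ref{thm:hardy}. Expanding $f$ in this basis gives
\[
f=q+R+\sum_{j=1}^bg_jv_j,
\]
where $q\in\R[x]^\ell$, $R\in\mathcal H^\ell$ tends to $0$, and $v_j\in\R^\ell$. The function $\xi\cdot f$ is a polynomial up to $o(1)$ exactly when $\xi$ is orthogonal to all $v_j$. Moreover, each $g_j$ differs from some $\xi\cdot f$ by a polynomial. Hence $v_1,\dots,v_b$ is a basis of $V$.

Assume that $\|h_i\|_\infty\le1$, and put
\[
\Psi^*(t,n)=\Psi\Big(n,\Big[q(n)+R(n)+\sum_jt_jv_j\Big]\Big).
\]
The averages on both sides of \eqref{eq:formula} have the form $\Ex\Psi^*(z_N)$. On the left, $z_N=(g_1(n),\dots,g_b(n),n)$ with $n$ as in Theorem \ref{thm:hardy}. On the right, $n$ is uniform in $\{1,\dots,N\}$ and, given $n$, the vector $\sum_jt_jv_j$ is uniform on a translate of $\Phi_N$. Let $z_N'$ be an independent copy of $z_N$. In both cases $(z_N,z'_N)$ is generic: apply Theorem \ref{thm:hardy} twice in the first case, and Theorem \ref{thm:criterion}(i) twice in the second.

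Call an index $i$ \emph{periodic} if every $v_j$ has $i$th coordinate $0$ and $q_i-q_i(0)\in\Q[x]$. For such $i$, the sequence $q_i(n)$ takes finitely many values modulo $1$, and $R_i$ has eventually constant sign. So there is a small constant $\theta_i$ such that $[q_i(n)+R_i(n)]=[q_i(n)+\theta_i]$ for large $n$ and $q_i(n)+\theta_i$ never lies in $\frac12+\Z$. In the definition of $\Psi^*$, replace $q_i$ by $q_i+\theta_i$ and $R_i$ by $0$ for these indices.

Let $\pi(t,n)=(n,\,q(n)+\sum_jt_jv_j)$. Choose a Lipschitz function $\phi_\delta$ with values in $[0,1]$ which is supported in $(-\frac12,\frac12)^{1+\ell}$ and equals $1$ on $[-\frac12+\delta,\frac12-\delta]^{1+\ell}$. Put
\[
F_\delta(z)=\sum_m\phi_\delta(\pi(z)-m)\Psi(m),\qquad
\psi_\delta(z)=\sum_m\phi_\delta(\pi(z)-m).
\]
Then $F_\delta$ is a basic family with one member, $\psi_\delta$ is a correlation, and
\[
\|\Psi^*(t,n)-F_\delta(t,n)\|_2\le1-\psi_\delta(t,n)+o_{n\to\infty}(1).
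\]
The nonperiodic coordinates of $q(n)+\sum_jt_jv_j$ are uniformly distributed modulo $1$ along large boxes. Hence $1-\M(\psi_\delta)\le2\ell\delta$ for small $\delta$.

Let $A_\delta\in L^\infty(X)$ be the value of an invariant mean on $F_\delta$. By genericity and Lemma \ref{lem:closure}(iii), both $\Ex\langle F_\delta(z_N),F_\delta(z_N')\rangle$ and $\Ex\langle F_\delta(z_N),A_\delta\rangle$ tend to $\|A_\delta\|_2^2$. So $\Ex F_\delta(z_N)\to A_\delta$ in $L^2(X)$, and
\[
\limsup_{N\to\infty}\|\Ex\Psi^*(z_N)-A_\delta\|_2\le2\ell\delta.
\]
The function $A_\delta$ is the same for the two choices of $z_N$. Letting $\delta\to0$ shows that both sequences of averages are Cauchy and have the same limit.
\end{proof}

\section{Proof of the criterion}\label{sec:criterion}

\subsection{An induction principle}

Theorems \ref{thm:mean} and \ref{thm:criterion} follow from one induction. It is a form of Bergelson's PET induction \cite{Ber}, as adapted to nilpotent groups by Leibman \cite{Lei}.

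Fix a unipotent affine map $\sigma$ of $Z$, and let $\Gamma$ be the group generated by $\sigma$ and the translations. The \emph{derived correlations} of a basic family $F:Z\to\mathcal K$ are the functions
\begin{equation}\label{eq:derived}
z\mapsto\m'_{(y,y')}\langle F(\gamma z+y),F(\gamma'z+y')\rangle,
\end{equation}
where $\gamma,\gamma'\in\Gamma$ and $\m'$ is any mean on $Z\times Z$.

\begin{proposition}\label{prop:PET}
Let $\mathcal Q$ be a linear space of bounded functions on $Z$ which contains the constants and is closed under uniform limits. Suppose that, whenever all derived correlations of a basic family $F$ belong to $\mathcal Q$, so does $\langle F(\cdot),u\rangle$ for every bounded family $u$. Then $\mathcal Q$ contains every correlation.
\end{proposition}

\begin{proof}
Choose linear coordinates $t_1,\dots,t_b$ and $n_1,\dots,n_a$ in which $U$ and $B$ are lower triangular, and give $t_i$ and $n_i$ weight $i$. The \emph{order} of a polynomial on $Z$ is its weighted degree. If $\psi$ has order at most $w\ge1$ and $\gamma\in\Gamma$, then $\psi\circ\gamma-\psi$ has order at most $w-1$. In each dimension $k$, fix a compactly supported Lipschitz function $\chi$ on $\R^k$ whose integer translates sum to $1$.

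\medskip\noindent\textbf{Step 1: All $P_{i,s}$ are trivial.}
Consider first $c(z)=\m_s\,a_se(\psi_s(z))$, where $\psi_s(t,n)=\xi_s\cdot t+p_s(n)$ has order at most $w$, and $a_s$ and $\xi_s$ are bounded. If $w=0$, then $c$ is constant. In general, $F_s=a_se(\psi_s)$ is a basic family with cutoff $\chi(y)e(y)$, and its derived correlations have the same form as $c$ with order at most $w-1$. By induction on $w$, $c\in\mathcal Q$.

Any correlation with trivial $P_{i,s}$ equals $\m_s\varphi_s(\pi_s(z))$, where the $\varphi_s$ are $\Z^k$-periodic, uniformly bounded and uniformly Lipschitz. By Fej\'er's theorem it is a uniform limit of sums of the functions just treated, so it belongs to $\mathcal Q$.

\medskip\noindent\textbf{Step 2: Types.}
Present a correlation as in \eqref{eq:basic}. Absorbing $P_{i,s}(0)$ into $h_{i,s}$, assume that $P_{i,s}(0)=1$. As part of the presentation, give each variable $m_j$ a weight $w_j\in\N$ such that the $j$th coordinate of every $\pi_s$ has order at most $w_j$.

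Suppose that $P_i=(P_{i,s})_s$ is not identically $1$. Let $\iota$ be the largest index such that $x_\iota(P_{i,s})$ is a nonzero polynomial for some $s$, and let $d\ge1$ be the largest weighted degree of these polynomials. The \emph{rank} of $P_i$ is $(\iota,d)$, and ranks are ordered lexicographically. The \emph{leading term} of $P_i$ is the family, indexed by $s$, of the homogeneous parts of $x_\iota(P_{i,s})$ of weighted degree $d$.

The \emph{type} of the presentation records the number of distinct leading terms of each rank. We compare two types at the largest rank where they differ. This is a well-ordering. We induct on the type, over all presentations at once. Step 1 covers the smallest type.

\medskip\noindent\textbf{Step 3: The induction step.}
Write $c=\langle F(\cdot),u\rangle$, where $F$ keeps only the factors with $P_i$ nontrivial and $\overline{u_s}$ is the product of the other $h_{i,s}$. Number the factors of $F$ so that $P_1$ has minimal rank. It suffices to express each derived correlation \eqref{eq:derived} as a finite sum of correlations of smaller type. The new index is $(y,y',s)$, with the iterated mean.

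Let $J=\{j:w_j\ge2\}$ and regard $\R^J$ as a subspace of $\R^k$. For $j\notin J$, the $j$th coordinate of $\pi_s(\gamma z+y)-\pi_s(z)$ does not depend on $z$. So we can write
\[
\pi_s(\gamma z+y)=\pi_s(z)+\pi'(z)+\beta'+\theta',\qquad
\pi_s(\gamma'z+y')=\pi_s(z)+\pi''(z)+\beta''+\theta''.
\]
Here $\beta',\beta''\in\Z^k$ and $\theta',\theta''\in[0,1)^k$, while $\pi',\pi''$ take values in $\R^J$ and have $j$th coordinates of order at most $w_j-1$. All of these depend on the new index. The parts of $\pi',\pi''$ which are linear in $t$ are uniformly bounded, since $\gamma,\gamma'$ are fixed.

Multiply $F_s(\gamma z+y)\overline{F_s(\gamma'z+y')}$ by $1=\sum_m\chi(\pi_s(z)-m)$. Write the summation variables of the two factors as
\[
m+m'+\beta'+\nu'\qquad\text{and}\qquad m+m''+\beta''+\nu'',
\]
where $m',m''\in\Z^J$ and $\nu',\nu''$ are integer vectors supported outside $J$. Only $(\nu',\nu'')$ in a fixed finite set contribute. Each such pair gives a correlation with variables $(m,m',m'')$, map $(\pi_s,\pi',\pi'')$ and cutoff
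\[
(v,v',v'')\mapsto\chi(v)\,\phi_s(v+v'+\theta'-\nu')\,\overline{\phi_s(v+v''+\theta''-\nu'')}.
\]
These cutoffs have uniformly bounded supports and Lipschitz constants. Give $m_j'$ and $m''_j$ weight $w_j-1$.

Apply $P_{1,s}(m)^{-1}$ inside the integral over $X$, and normalize the polynomial maps at $0$. They become
\begin{equation}\label{eq:new}
P_{1,s}(m)^{-1}\,P_{i,s}(m+m'+\beta'+\nu')\,P_{i,s}(\beta'+\nu')^{-1},
\end{equation}
together with the same expressions with double primes. If $P_i$ has rank $(\iota,d)$, all three factors lie in $G_\iota$, so their $\iota$th coordinates add. Substituting $m+m'+\beta'+\nu'$ for $m$ changes $x_\iota(P_{i,s}(m))$ only by terms of weighted degree less than $d$. This leaves three possibilities.
\begin{itemize}
\item If $P_i$ has larger rank than $P_1$, then \eqref{eq:new} has the same rank and leading term as $P_i$.
\item If the ranks agree and the leading terms differ, then \eqref{eq:new} has that rank, and its leading term is the difference of the two.
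\item If the ranks and the leading terms agree, then \eqref{eq:new} is trivial or has smaller rank.
\end{itemize}
Thus the number of leading terms drops by one at the rank of $P_1$ and is unchanged at all larger ranks. The type has decreased.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:mean} and \ref{thm:criterion}}

The first proof tests an average against limits of averages of the same kind. This is the idea behind Walsh's argument \cite{Wal}; see also \cite{Aus,Liu}.

\begin{proof}[Proof of Theorem \ref{thm:mean}]
Let $\sigma$ be the identity, and let $\mathcal Q$ consist of the bounded functions on which all invariant means agree. Suppose that the derived correlations of $F$ lie in $\mathcal Q$. Let $\rho^1,\rho^2$ be invariant means and put $A_j=\rho^j(F)\in\mathcal K$. The function
\[
\langle F(z),A_j\rangle=\rho^j_y\langle F(z),F(z+y)\rangle
\]
is a derived correlation. Applying $\rho^1$ and $\rho^2$ to it gives $\langle A_1,A_j\rangle=\langle A_2,A_j\rangle$ for $j=1,2$. Hence $A_1=A_2$, and $\langle F(\cdot),u\rangle\in\mathcal Q$ for all $u$. Now apply Proposition \ref{prop:PET}.
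\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $\sigma$ be the identity in case (i) and the given map in case (ii). Let $\rho$ be the limit of the laws of $z_N$ along any nonprincipal ultrafilter, and fix an invariant mean $\mathsf M$ on $Z$. We apply Proposition \ref{prop:PET} to the space $\mathcal Q$ of bounded functions on which $\rho$ and $\mathsf M$ agree. Suppose that the derived correlations of $F$ lie in $\mathcal Q$, and let $c=\langle F(\cdot),u\rangle$. We must show that $\rho(c)=\M(c)$.

\medskip\noindent\textbf{Step 1: $\rho_zc(z+v)=\rho(c)$ for all $v\in H$.}
In case (i) this is the hypothesis. In case (ii) it is an instance of the Mautner phenomenon \cite{Mau}. On the linear span of the functions $F\circ\gamma$, $\gamma\in\Gamma$, define
\[
(F_1,F_2)=\rho_z\langle F_1(z),F_2(z)\rangle=\mathsf M_z\langle F_1(z),F_2(z)\rangle.
\]
The two expressions agree by our assumption on derived correlations. Let $\mathcal V$ be the resulting Hilbert space. Since $\M$ is $\Gamma$-invariant, the operators
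\[
\Sigma F_1=F_1\circ\sigma,\qquad \tau_vF_1=F_1(\cdot+v)\quad(v\in\R^b)
\]
are unitary on $\mathcal V$. They satisfy $\tau_v\Sigma=\Sigma\tau_{Uv}$, and $v\mapsto\tau_v$ is strongly continuous because $F$ is uniformly continuous.

By the Cauchy--Schwarz inequality, the functional $F_1\mapsto\rho_z\langle F_1(z),u\rangle$ is bounded on $\mathcal V$, so it equals $(\cdot,\zeta)$ for some $\zeta\in\mathcal V$. Since $\rho$ is $\sigma$-invariant, $\Sigma\zeta=\zeta$. Hence $(\tau_{Uv}\zeta,\zeta)=(\tau_v\zeta,\zeta)$ for all $v$. This says that the spectral measure of $\zeta$ for $(\tau_v)$, a finite measure on $\R^b$, is invariant under the transpose $U^\top$.

Every orbit of a unipotent matrix is either a fixed point or tends to infinity. By Poincar\'e recurrence, the spectral measure is concentrated on $\ker(U^\top-I)$, which is the annihilator of $(U-I)\R^b$. So $\tau_v\zeta=\zeta$ for $v\in H$, and $\rho_zc(z+v)=(\tau_vF,\zeta)=(F,\zeta)=\rho(c)$.

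\medskip\noindent\textbf{Step 2: Averaging over $H$.}
For $R\in\N$, let $\lambda^R$ be the normalized Haar measure on the cube of radius $R$ in $H$. Below, $\lim_R$ is taken along a nonprincipal ultrafilter, and $\lambda^\infty=\lim_R\lambda^R$. For $R\le\infty$ put
\[
F_R(z)=\lambda^R_yF(z+y),\qquad c_R=\langle F_R(\cdot),u\rangle.
\]
By Step 1 and uniform continuity, $\rho(c_R)=\rho(c)$ for finite $R$. We claim that this also holds for $R=\infty$.

The function $k(z,y,y')=\langle F(z+y),F(z+y')\rangle$ is a correlation on $Z\times H\times H$. Expanding the square gives
\[
\|F_R(z)-F_\infty(z)\|^2=
\big(\lambda^R_y\lambda^R_{y'}-\lambda^R_y\lambda^\infty_{y'}-\lambda^\infty_y\lambda^R_{y'}+\lambda^\infty_y\lambda^\infty_{y'}\big)k(z,y,y').
\]
Each of the four terms is a derived correlation, so $\rho$ and $\mathsf M$ agree on this function. After applying $\lim_R\mathsf M_z$, each term becomes the value on $k$ of an invariant mean on $Z\times H\times H$. By Theorem \ref{thm:mean}, the four values are equal. Therefore
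\[
\lim_R\rho_z\|F_R(z)-F_\infty(z)\|^2=0,
\]
and the claim follows from the Cauchy--Schwarz inequality.

By Lemma \ref{lem:closure}, $c_\infty$ is a correlation. It is constant on the cosets of $H$, and restricting it to a complement of $H$ shows that it comes from a correlation on $Z/H$. The hypothesis on the image of $(z_N)$ gives $\rho(c_\infty)=\M(c_\infty)$. Finally, $\M(c_\infty)=\M(c)$, because $c\mapsto\mathsf M_z\lambda^\infty_yc(z+y)$ is an invariant mean. Thus $\rho(c)=\M(c)$.
\end{proof}

\begin{thebibliography}{DKKST}
\small

\bibitem[Aus]{Aus} T. Austin, A proof of Walsh's convergence theorem using couplings, \emph{Int. Math. Res. Not.} (2015), 6661--6674.

\bibitem[Ber]{Ber} V. Bergelson, Weakly mixing PET, \emph{Ergodic Theory Dynam. Systems} \textbf{7} (1987), 337--349.

\bibitem[BLL]{BLL} V. Bergelson, A. Leibman and E. Lesigne, Intersective polynomials and the polynomial Szemer\'edi theorem, \emph{Adv. Math.} \textbf{219} (2008), 369--388.

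\bibitem[BMR]{BMR} V. Bergelson, J. Moreira and F. K. Richter, Multiple ergodic averages along functions from a Hardy field: convergence, recurrence and combinatorial applications, \emph{Adv. Math.} \textbf{443} (2024), 109597.

\bibitem[BR]{BR} V. Bergelson and M. Reilly, Weighted averages and applications to sets of multiple recurrence, arXiv:2609.16554.

\bibitem[Bos]{Bos} M. Boshernitzan, An extension of Hardy's class $L$ of ``orders of infinity'', \emph{J. Analyse Math.} \textbf{39} (1981), 235--255.

\bibitem[DKKST]{DKKST} S. Donoso, A. Koutsogiannis, B. Kuca, W. Sun and K. Tsinas, Seminorm estimates and joint ergodicity for pairwise independent Hardy sequences, arXiv:2410.15130.

\bibitem[Fr10]{Fr10} N. Frantzikinakis, Multiple recurrence and convergence for Hardy sequences of polynomial growth, \emph{J. Anal. Math.} \textbf{112} (2010), 79--135.

\bibitem[Fr15]{Fr15} N. Frantzikinakis, A multidimensional Szemer\'edi theorem for Hardy sequences of different growth, \emph{Trans. Amer. Math. Soc.} \textbf{367} (2015), 5653--5692.

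\bibitem[Fr16]{Fr16} N. Frantzikinakis, Some open problems on multiple ergodic averages, \emph{Bull. Hellenic Math. Soc.} \textbf{60} (2016), 41--90.

\bibitem[FK]{FK} N. Frantzikinakis and B. Kuca, Ergodic averages for sparse corners, arXiv:2510.27627.

\bibitem[FS]{FS} N. Frantzikinakis and D. Sclosa, Multidimensional Szemer\'edi theorem for pairwise independent jointly intersective polynomials, arXiv:2610.18657.

\bibitem[KM]{KM} M. I. Kargapolov and Ju. I. Merzljakov, \emph{Fundamentals of the Theory of Groups}, Springer, 1979.

\bibitem[KKS]{KKS} A. Koutsogiannis, B. Kuca and W. Sun, Structure of 2-step nilpotent ergodic averages for distinct-degree polynomials, arXiv:2607.29368.

\bibitem[Lei]{Lei} A. Leibman, Multiple recurrence theorem for measure preserving actions of a nilpotent group, \emph{Geom. Funct. Anal.} \textbf{8} (1998), 853--931.

\bibitem[Liu]{Liu} Z. Liu, Norm convergence of generalized polynomial ergodic averages, arXiv:2612.02228.

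\bibitem[Mau]{Mau} F. I. Mautner, Geodesic flows on symmetric Riemann spaces, \emph{Ann. of Math.} \textbf{65} (1957), 416--431.

\bibitem[Ric]{Ric} F. K. Richter, Uniform distribution in nilmanifolds along functions from a Hardy field, \emph{J. Anal. Math.} \textbf{149} (2023), 421--483.

\bibitem[Tsi]{Tsi} K. Tsinas, Joint ergodicity of Hardy field sequences, \emph{Trans. Amer. Math. Soc.} \textbf{376} (2023), 3191--3263.

\bibitem[Wal]{Wal} M. N. Walsh, Norm convergence of nilpotent ergodic averages, \emph{Ann. of Math.} \textbf{175} (2012), 1667--1688.

\end{thebibliography}

\end{document}
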